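\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{mainlemma}[thm]{Main Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\def\R{\mathbb{R}}
\def\H{\mathcal{H}}
\def\T{\mathcal{T}}
\def\A{\mathcal{A}}
\def\N{\mathcal{N}}
\def\eps{\varepsilon}
\def\fa{\mathfrak{a}}
\def\fb{\mathfrak{b}}
\def\fc{\mathfrak{c}}
\def\tA{\widetilde{A}}

\title[Principal values and rectifiability]{Higher order Riesz transforms and rectifiability of arbitrary measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, where a measure in $\R^d$ has positive upper $s$-density and its $s$-dimensional Riesz transform of a given odd order exists in principal value, the measure is a sum of rectifiable measures of integer dimensions at most $s$. No upper bound on the density is assumed. In the plane we also treat two general classes of kernels.
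\end{abstract}

\maketitle

\section{Introduction}

Call a measure on $\R^d$ \emph{$m$-rectifiable} if it is absolutely continuous with respect to the Hausdorff measure $\H^m$ and is carried by countably many Lipschitz images of $\R^m$. Thus $0$-rectifiable means purely atomic.

Let $P=(P_1,\dots,P_N)$ be an orthonormal basis of the real homogeneous harmonic polynomials of degree $k$ on $\R^d$. By the addition theorem we may scale it so that $|P(y)|=|y|^k$. Put $Y_k(y)=P(y)/|y|^k$. The kernel $Y_k(y)/|y|^s$ is the Riesz kernel when $k=1$. When $d=2$ and $s=1$ it is the Huovinen kernel $z^k/|z|^{k+1}$. Our main result is the following.

\begin{thm}\label{main}
Let $d\geq2$, let $k$ be odd, let $0<s<d$, and set $\Omega=Y_k$. Let $\mu$ be a finite Borel measure on $\R^d$ and $E$ a Borel set. Assume that for $\mu$-a.e. $x\in E$,
\begin{equation}\label{dens}
\limsup_{r\to0}\frac{\mu(B(x,r))}{r^s}\in(0,\infty]
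\end{equation}
and
\begin{equation}\label{pv}
\lim_{r\to0}\int_{|x-y|>r}\frac{\Omega(x-y)}{|x-y|^s}\,d\mu(y)\quad\text{exists}.
\end{equation}
Then $\mu|_E=\mu_0+\mu_1+\dots+\mu_{\lfloor s\rfloor}$, where each $\mu_m$ is $m$-rectifiable.
\end{thm}

Each summand can occur, as one sees from $\H^m$ on an $m$-dimensional disc. Lebesgue measure on a ball shows that \eqref{dens} cannot be omitted. Principal values of smooth odd $m$-dimensional kernels exist on $m$-rectifiable measures (see \cite[Theorem 1.5]{CGTW}), so we obtain a characterization.

\begin{cor}
Let $\Omega=Y_k$ with $k$ odd, $0<s<d$, $0<\H^s(E)<\infty$, and $\mu=\H^s|_E$. Then \eqref{pv} holds $\mu$-a.e. if and only if $s$ is an integer and $\mu$ is $s$-rectifiable.
\end{cor}

Under a positive lower density hypothesis, results of this kind go back to Mattila \cite{M}, Mattila and Preiss \cite{MP}, and Huovinen \cite{H1}; see \cite{CGTW} for a recent anisotropic version. For measures of positive and \emph{finite} upper density, the case $k=1$ is due to Tolsa \cite{T2} for integer $s$, and to Ruiz de Villa and Tolsa \cite{RT} for non-integer $s$. For the Cauchy transform, Tolsa \cite{T1} also allowed infinite density, using curvature.

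The work closest to ours is that of Jaye and Merch\'an \cite{JM}. They proved the case $d=2$, $s=1$ for every odd $k$, assuming finite upper density, and they raised the problem of spherical harmonic kernels in higher dimensions. Theorem \ref{main} covers all dimensions and codimensions and removes the upper density bound. The latter appears to be new already for the Huovinen transform, and for the Riesz transforms with $s>1$.

One cannot replace $Y_k$ by an arbitrary single harmonic polynomial. For example, if $\Omega$ is odd in $y_1$, as is $y_1y_2y_3/|y|^3$, then by symmetry \eqref{pv} holds a.e. for $\H^2$ on the product of $[0,1]$ with the four-corner Cantor set. Nor can \eqref{pv} be replaced by $L^2$-boundedness \cite{JN}.

\subsection{Other kernels in the plane}
Villa \cite{V} considered odd $C^2$ maps $\Omega$ of the circle to itself with bi-Lipschitz constant close to $1$, for measures of positive lower and finite upper density. It is asked in \cite{JM} whether the lower density hypothesis is needed. We show that neither it, nor the upper bound, nor the smallness of the perturbation is needed.

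\begin{thm}\label{plane}
Let $d=2$, $s=1$, and let $\Omega$ be an odd function on the circle, extended to be homogeneous of degree $0$. Let $\mu$ be a finite Borel measure for which \eqref{dens} and \eqref{pv} hold $\mu$-a.e. on a Borel set $E$. Assume one of the following:
\begin{itemize}
\item[(i)] $\Omega$ is a $C^2$ diffeomorphism of the circle;
\item[(ii)] $\Omega$ is real analytic with values in $\R^N$, the vectors $\Omega(\theta)$ and $\Omega'(\theta)$ are linearly independent for every $\theta$, and the $\limsup$ in \eqref{dens} is finite $\mu$-a.e. on $E$.
\end{itemize}
Then $\mu|_E$ is the sum of a purely atomic measure and a $1$-rectifiable measure.
\end{thm}

Some non-degeneracy of $\Omega$ is necessary, by an example of Huovinen \cite{H2}. We do not characterize all the admissible kernels.

\subsection{An overview of the proof}
We argue by contradiction and study a class $\T$ of blow-ups of $\mu$. Its members are symmetric measures in the sense of Mattila \cite{M}. The argument of \cite{JM} relies on a complete list of the relevant symmetric measures. We need only one flat measure in $\T$ of dimension at most $s$. It is found in Section \ref{symsec}, by means of an analyticity idea that Kirchheim and Preiss \cite{KP} used for uniformly distributed measures.

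We then take a flat measure in $\T$ of least dimension $m$. The case $m=0$ is excluded in Section \ref{atomsec}. This step is delicate because a point mass can break up into a symmetric configuration, such as an equilateral triangle when $d=2$ and $k=3$. It uses the sharp truncation in \eqref{pv}.

If $m\geq1$, we run a stopping time argument in the manner of David and Semmes \cite{DS} and L\'eger \cite{L}. Following Tolsa \cite{T2}, we then linearize the operator on a graph of small slope. Unlike \cite{T2,JM}, we use the tangential part of the kernel as well as the normal part. The tangential part controls the density, so there is no need to start from a ball of nearly maximal density, or to assume any growth condition.

\section{Notation and preliminaries}

\subsection{Notation}
Throughout, $\Omega$ is either $Y_k$ or a kernel from Theorem \ref{plane}, and $\Omega(0)=0$. ``Case (i)'' and ``case (ii)'' refer to that theorem.
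\begin{itemize}
\item Balls are closed. Measures are Radon, and their convergence is tested against $C_c(\R^d)$.
\item $\nu_{x,r}(S)=\nu(x+rS)$. When a dimension $m$ is fixed, $\nu^{x,r}=r^{-m}\nu_{x,r}$.
\item $\dist(\nu,\nu')$ is the supremum of $\int g\,d(\nu-\nu')$ over $1$-Lipschitz $g$ supported in $B(0,1)$.
\item A measure is \emph{flat of dimension $m$} if it equals $c\H^m|_V$, with $c>0$ and $V$ an $m$-dimensional linear subspace.
\item A \emph{test kernel} is a function $\psi(y)=\Omega(y)\varphi(|y|)$ with $\varphi\in C_c^\infty(0,\infty)$. We let $Z(\nu)$ be the set of points at which $\psi*\nu$ vanishes for every test kernel. We call $\nu$ \emph{symmetric} if $\supp\nu\subset Z(\nu)$.
\end{itemize}

\subsection{Two facts about kernels}
To first order along a plane, our kernels contain the Riesz kernel.

\begin{lemma}\label{riesz}
For each subspace $V$ with $1\leq\dim V<d$ there is a linear map $L_V:\R^N\to\R^d$ such that
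$$L_V\Omega(y)=\frac y{|y|}+O\Bigl(\frac{\dist(y,V)^2}{|y|^2}\Bigr).$$
The norm of $L_V$ and the implied constant are bounded uniformly in $V$.
\end{lemma}

\begin{proof}
For $Y_k$ we may rotate so that $V\subset\{y_d=0\}$. Every homogeneous polynomial agrees modulo $y_d^2$ with a harmonic one of the same degree, as one sees by solving Laplace's equation recursively in powers of $y_d$. Apply this to the polynomials $|y|^{k-1}y_i$. In Theorem \ref{plane}, if $V=\R e^{i\theta}$, let $L_V$ send $\Omega(\theta)$ to $e^{i\theta}$ and $\Omega'(\theta)$ to $ie^{i\theta}$.
\end{proof}

The next result combines \cite[Theorem 1.3]{T3} with standard Calder\'on--Zygmund theory \cite[Chapter 2]{T4}.

\begin{thmx}\label{CZ}
Let $K$ be an odd $C^2$ kernel with $|\nabla^iK(y)|\leq C_K|y|^{-m-i}$ for $i=0,1,2$. Let $\Gamma$ be the graph of a $1$-Lipschitz map $\R^m\to\R^{d-m}$. The maximal truncated operator $T_*$ with kernel $K$ is bounded on $L^p(\H^m|_\Gamma)$ for $1<p<\infty$. It is also bounded from finite signed measures on $\R^d$ to $L^{1,\infty}(\H^m|_\Gamma)$. The norms are at most $C(d,p)C_K$.
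\end{thmx}

\subsection{The class of blow-ups}
\emph{For the rest of the paper we suppose that the conclusion of Theorem \ref{main} or \ref{plane} fails.} By exhaustion and Egorov's theorem, there is then a compact set $G_0\subset E\cap\supp\mu$ of positive measure such that
\begin{equation}\label{pure}
\text{no nonzero restriction of $\mu|_{G_0}$ is $m$-rectifiable for an integer $m\in[0,s]$,}
\end{equation}
and
$$\omega(t):=\sup_{x\in G_0}\ \sup_{0<a<b\leq t}\Bigl|\int_{a<|x-y|\leq b}\frac{\Omega(x-y)}{|x-y|^s}\,d\mu(y)\Bigr|\to0\quad\text{as }t\to0.$$
In case (ii) we also arrange that $\mu(B(x,r))\leq Cr$ for $x\in G_0$ and $r>0$. By the density theorem there are compact sets $G_0\supset G_1\supset\cdots$, with $\mu(\bigcap G_i)>0$, such that
$$\mu(B(x,r)\setminus G_i)/\mu(B(x,r))\to0\quad\text{as $r\to0$, uniformly for }x\in G_{i+1}.$$

A sequence $\mu_j=c_j^{-1}\mu_{x_j,r_j}$ is \emph{admissible} if $r_j\to0$, each $G_i$ contains all but finitely many $x_j$, and $r_j^s\omega(Rr_j)/c_j\to0$ for every $R>0$. In case (ii) we also require $c_j=r_j$. Let $\T$ be the set of nonzero limits of admissible sequences.

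\begin{lemma}\label{good}
Let $\mu_j\to\nu$ be admissible. For large $j$ there are compact sets $0\in H_j\subset F_j\subset(G_0-x_j)/r_j$ with the following properties, for every $R>0$.
\begin{enumerate}
\item $\mu_j(B(0,R)\setminus H_j)\to0$.
\item $\mu_j(B(x,r)\setminus F_j)\leq o(1)\mu_j(B(x,r))$, uniformly for $x\in H_j$ and $r\leq R$.
\item Uniformly for $x\in F_j$ and for $g$ compactly supported in $(0,R]$,
$$\Bigl|\int\frac{\Omega(x-y)}{|x-y|^s}\,g(|x-y|)\,d\mu_j(y)\Bigr|\leq o(1)\operatorname{Var}(g).$$
\item Let $m\leq s$ (with $m=1$ in case (ii)), $y_j\in F_j$ and $0<t_j\leq R$. Suppose that $\mu_j^{y_j,t_j}\to\nu'\neq0$ along a subsequence. Then $\nu'\in\T$, and $Z(\nu')$ contains every limit point of the sets $(F_j-y_j)/t_j$ along that subsequence.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $F_j=(G_{i_j}-x_j)/r_j$ and $H_j=(G_{i_j+1}-x_j)/r_j$. If $i_j$ is constant, then (1) and (2) hold. They therefore persist if $i_j\to\infty$ slowly enough. Part (3) follows from admissibility by integration by parts. In (4) the new sequence is admissible because $t_j^{s-m}$ is bounded. The last assertion is (3) with $g(r)=t_j^{-m}r^s\varphi(r/t_j)$.
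\end{proof}

Taking $t_j=1$, we see that each $\nu\in\T$ is symmetric and that $0\in Z(\nu)$. We also see that $c\nu_{z,r}\in\T$ for $z\in\supp\nu$ and $c,r>0$, provided $c=1/r$ in case (ii). A diagonal argument shows that nonzero limits of members of $\T$ belong to $\T$. In case (ii), every $\nu\in\T$ satisfies $\nu(B(z,r))\lesssim r$ for $z\in\supp\nu$.

Finally, there is $\nu\in\T$ with
\begin{equation}\label{growth}
\nu(B(0,1))>0\quad\text{and}\quad\nu(B(0,R))\lesssim R^s\ \text{ for }R\geq1.
\end{equation}
To see this, blow up at a point $x\in\bigcap G_i$ where \eqref{dens} holds. If the $\limsup$ is finite, take radii $r_j$ realizing it and $c_j=r_j^s$. Otherwise let $r_j$ maximize $r^{-s}\mu(B(x,r))$ over $r\geq1/j$, up to a factor $2$, and take $c_j=\mu(B(x,r_j))$.

\section{Symmetric measures}\label{symsec}

\subsection{Measures close to a plane}

\begin{lemma}\label{rigid}
There is $\alpha_0>0$ with the following property. Let $V$ be a subspace of dimension $m\in[1,d-1]$, and let $0\in Z(\nu)$.
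\begin{enumerate}
\item If $\dist(\nu,\H^m|_V)\leq\alpha_0$, then near $0$ the set $Z(\nu)$ lies in an $m$-dimensional $C^1$ manifold.
\item If $\dist(\nu^{0,R},\H^m|_V)\leq\alpha_0$ for all $R\geq1$, then $Z(\nu)$ lies in an $m$-dimensional linear subspace.
\end{enumerate}
In particular, a flat measure $\nu$ of dimension $m$ has $Z(\nu)=\supp\nu$.
\end{lemma}

\begin{proof}
Fix a nonzero $\varphi\geq0$ in $C_c^\infty(0,1/2)$. Let $\psi(y)$ be the $V^\perp$-component of $\varphi(|y|)L_V\Omega(y)$. By Lemma \ref{riesz}, $\partial_e\psi(y)=e\varphi(|y|)/|y|$ for $y\in V$ and $e\perp V$. So the derivative of $\psi*\H^m|_V$ at $0$ is a positive multiple of the identity on $V^\perp$. Since $\nabla\psi$ is Lipschitz, $\nabla(\psi*\nu)(0)$ has rank $d-m$ whenever $\dist(\nu,\H^m|_V)\leq\alpha_0$, uniformly in $\nu$. The implicit function theorem gives (1).

In (2), the functions $g_R=\psi*\nu^{0,R}$ are bounded in $C^2(B(0,1/4))$. For $z\in Z(\nu)$ they vanish at $0$ and at $z/R$, so $\nabla g_R(0)z=O(1/R)$. Hence $Z(\nu)$ lies in the kernel of any limit point of $\nabla g_R(0)$ as $R\to\infty$, and such a limit has rank $d-m$.
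\end{proof}

\subsection{The structure of symmetric measures for $Y_k$}

\begin{lemma}\label{grad}
Let $M\subset Z(\nu)$ be a smooth embedded manifold of dimension $l\in[1,d-1]$. If $X$ is a smooth tangent field with compact support in $M$, then
$$\Bigl|\int_M\dv_MX\,d\nu\Bigr|\lesssim\int_M|X|\,d\H^l\cdot\limsup_{\rho\to0}\sup_{x\in\supp X}\frac{\nu(B(x,\rho)\setminus M)}{\rho^{l+1}}.$$
\end{lemma}

\begin{proof}
Take $\varphi$ as in the previous proof, and put $\Phi(t)=\int_t^\infty\varphi$. For $x\in\supp X$ and nearby $y\in M$ we have $\dist(x-y,T_xM)=O(|x-y|^2)$. Applying $L_{T_xM}$ to the identity $\int\Omega(x-y)\varphi(|x-y|/\rho)\,d\nu(y)=0$ therefore gives
$$\Bigl|\int_M\frac{x-y}{|x-y|}\,\varphi\Bigl(\frac{|x-y|}\rho\Bigr)d\nu(y)\Bigr|\lesssim\nu(B(x,\rho)\setminus M)+C_X\rho^2\nu(B(x,\rho)\cap M).$$
Pair the integral with $\rho^{-l-1}X(x)$, and integrate in $x$ against $\H^l|_M$. By Fubini's theorem the last term contributes $O(\rho)$. After an integration by parts on $M$, the left side becomes
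$$\int_M\rho^{-l}\int_M\dv_MX(x)\,\Phi\Bigl(\frac{|x-y|}\rho\Bigr)d\H^l(x)\,d\nu(y).$$
As $\rho\to0$ this tends to a positive multiple of $\int_M\dv_MX\,d\nu$.
\end{proof}

We use two standard facts about the zero set of a nonzero real analytic function on $\R^d$; see \cite{BM,KR}. First, it has a locally finite partition into connected semianalytic submanifolds, called strata, such that each $\overline M\setminus M$ is a union of strata of smaller dimension than $M$. Second, a stratum $M$ of dimension $l$ satisfies $\H^l(M\cap B(x,\rho))\lesssim\rho^l$ for $\rho\leq1$, locally uniformly in $x\in\R^d$.

\begin{prop}\label{structure}
Let $\Omega=Y_k$, and let $\nu$ be symmetric with polynomial growth. Then $Z(\nu)$ is the zero set of a real analytic function. Either $\nu$ has a polynomial density, or
$$\nu=\sum_Mc_M\H^{\dim M}|_M,$$
where $M$ runs over the strata of $Z(\nu)$ and the $c_M\geq0$ are constants.
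\end{prop}

\begin{proof}
Put $g_t=(Pe^{-t|\cdot|^2})*\nu$. By uniqueness for the Laplace transform, $x\in Z(\nu)$ if and only if $g_t(x)=0$ for all $t\in[1,2]$. So $Z(\nu)$ is the zero set of the analytic function $\int_1^2|g_t|^2dt$. If $Z(\nu)=\R^d$, then Hecke's identity gives $P\widehat\nu=0$. Since $P$ vanishes only at $0$, the measure $\nu$ is then a polynomial.

Otherwise we show that $\nu|_M=c_M\H^l|_M$, by downward induction on $l=\dim M$. The case $l=0$ is trivial. If $M$ is not in the closure of another stratum, then near $M$ the measure $\nu$ is carried by $M$. Lemma \ref{grad} then shows that $\nu|_M$ has constant density.

Suppose instead that $M\subset\overline{M'}$ with $\dim M'>l$. By induction, $\nu(B(x,\rho)\setminus M)\lesssim\rho^{l+1}$ for small $\rho$, locally uniformly on $M$. By Lemma \ref{grad}, $\nu|_M$ has a locally Lipschitz density. If this density were positive at some $x$, then $\rho^{-l}\nu_{x,\rho}$ would converge to a flat measure of dimension $l$. By Lemma \ref{rigid}(1), $Z(\nu)$ would lie in an $l$-dimensional manifold near $x$. This is impossible, because $M'$ accumulates at $x$. Hence $c_M=0$.
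\end{proof}

\subsection{Finding a flat blow-up}
Consider the following property of an integer $m\geq1$.
\begin{itemize}
\item[$(\mathrm F_m)$] Every $\nu\in\T$ that has polynomial growth and is supported in an $m$-dimensional linear subspace is flat of dimension $m$.
\end{itemize}

\begin{prop}\label{flatY}
Let $\Omega=Y_k$. Then $\T$ contains a flat measure of dimension at most $s$. If $m$ is the least such dimension and $m\geq1$, then $(\mathrm F_m)$ holds.
\end{prop}

\begin{proof}
Let $m$ be the least dimension of a flat measure in $\T$, with $m=d$ if there is none. Let $\nu\in\T$ have polynomial growth. Blowing up at a point of a stratum with $c_M>0$ produces a flat measure in $\T$, so $\dim M\geq m$. In either alternative of Proposition \ref{structure}, it follows that
\begin{equation}\label{small}
\nu(B(0,\rho))=O(\rho^m)\quad\text{as }\rho\to0.
\end{equation}
Suppose that $1\leq m<d$ and that $\nu$ is supported in an $m$-dimensional subspace $W$. Then some stratum is open in $W$, so $W\subset Z(\nu)$ by analyticity. Lemma \ref{grad} with $M=W$ shows that $\nu$ is flat.

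It remains to exclude $m>s$. In that case fix $t\in(s,m)$ and take $\nu$ as in \eqref{growth}. Put
$$a_i=\log_2\frac{\nu(B(0,2^i))}{\nu(B(0,2^{i-1}))}\geq0,\qquad\text{so that}\quad\sum_{i=1}^Ja_i\leq sJ+C.$$
Consider the indices $n\leq J$ such that
$$\sum_{n-l<i\leq n}a_i\leq tl\quad\text{and}\quad\sum_{n<i\leq n+l}a_i\leq Ll\qquad\text{for all }1\leq l\leq n.$$
By greedily selecting disjoint intervals on which an inequality fails, we see that the first condition excludes at most $(sJ+C)/t$ indices and the second at most $(2sJ+C)/L$. So for a large fixed $L$ there are infinitely many such $n$. Along them, a subsequence of $\nu_{0,2^n}/\nu(B(0,2^n))$ converges to some $\nu'\in\T$. This limit has polynomial growth, and $\nu'(B(0,2^{-l}))\geq2^{-tl}$ for all $l$. That contradicts \eqref{small}.
\end{proof}

\section{Excluding point masses}\label{atomsec}

\begin{prop}\label{noatom}
The point mass $\delta_0$ does not belong to $\T$.
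\end{prop}

In case (ii) this follows from linear growth. In the other cases $|\Omega|=1$. Suppose that an admissible sequence $\mu_j$ converges to $\delta_0$.

\subsection{The tree of clusters}
A \emph{cluster} is a sequence $\fc=(\fc_j)$ of Borel subsets of $H_j$ such that $\mu_j(\fc_j)$ has a limit $\kappa(\fc)\in(0,\infty)$ and
\begin{equation}\label{cluster}
\sup_{x\in\fc_j,\ r>0}\Bigl|\int_{\fc_j\cap B(x,r)}\Omega(x-y)\,d\mu_j(y)\Bigr|\to0.
\end{equation}
By Lemma \ref{good}(1) and (3), the sets $H_j\cap B(0,1)$ form a cluster. For each cluster we choose points $x_j(\fc)\in\fc_j$ and put $r_j(\fc)=\operatorname{diam}\fc_j$. By \eqref{pure} there are no atoms in $H_j$, so $r_j(\fc)>0$.

Translate $x_j(\fc)$ to $0$ and dilate $\fc_j$ to have diameter $1$, keeping masses unchanged. Along a subsequence, the measures $\mu_j|_{\fc_j}$ converge to some $\nu$. The sets converge to a compact set $X$ of diameter $1$, and $\supp\nu\subset X\subset Z(\nu)$ by \eqref{cluster}.

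In case (i) this is already absurd. Suppose that $\supp\nu$ has positive diameter, attained at a point $z$. The directions from $z$ to the nearly farthest points of $\supp\nu$ lie in an arc of length less than $\pi$. The odd homeomorphism $\Omega$ maps this arc into an open half-plane, so $z\notin Z(\nu)$. Thus $\nu$ is a point mass, and $Z(\nu)$ is a single point.

From now on $\Omega=Y_k$. If $a\in\mathbb C^d$ and $a\cdot a=0$, then $(a\cdot y)^k$ is harmonic. So for $z\in X$, the number $a\cdot z$ is a root of the polynomial $\zeta\mapsto\int(\zeta-a\cdot y)^kd\nu(y)$, which has degree $k$. Such vectors $a$ span $\mathbb C^d$, so $X$ is finite. If $b$ is an atom of $\nu$ and $z\in X\setminus\{b\}$, then $\int\Omega(z-y)\,d\nu(y)=0$ forces $\nu\{b\}\leq\kappa(\fc)/2$.

For each atom $b$, intersect the rescaled set with $B(b,\eta_j)$. Here $\eta_j\to0$ so slowly that the masses of both $B(b,\eta_j)$ and $B(b,3\eta_j)$ tend to $\nu\{b\}$. Undoing the rescaling gives a new cluster, which we call a \emph{child} of $\fc$. The children $\fc'$ of $\fc$ are finite in number and satisfy
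$$\sum_{\fc'}\kappa(\fc')=\kappa(\fc),\qquad\kappa(\fc')\leq\kappa(\fc)/2,\qquad r_j(\fc')=o(r_j(\fc)).$$
Distinct children $\fc',\fc''$, called siblings, determine a vector
$$v(\fc',\fc'')=\lim_j\frac{x_j(\fc')-x_j(\fc'')}{r_j(\fc)}\neq0.$$

Iterating and passing to a diagonal subsequence, we obtain a countable tree of clusters, which we call nodes. The masses $\kappa$ define a non-atomic measure $\kappa$ on its infinite branches. We may assume that all the sequences
$$\frac{r_j(\fa)}{r_j(\fb)}\qquad\text{and}\qquad\frac{|x_j(\fa_1)-x_j(\fa_2)|-|x_j(\fa_3)-x_j(\fa_4)|}{r_j(\fb)}$$
converge in $[-\infty,\infty]$. Write $\fa\preceq\fb$ if $r_j(\fa)=O(r_j(\fb))$. This is a total preorder.

\subsection{Choosing a subtree}
Different nodes may split at very different rates. Say that $\fb$ \emph{resolves} $\fc$ if $\kappa$-a.e. branch through $\fc$ contains a node $\fa\preceq\fb$. Let $\N(\fc)$ be the set of nodes that resolve $\fc$. These sets are upward closed for $\preceq$, so they are totally ordered by inclusion. Moreover $\fc\in\N(\fc)$, and $\N(\fc)$ is the smallest of the sets $\N(\fc')$ as $\fc'$ runs over the children of $\fc$.

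We count each node among its own descendants. A \emph{subtree} $\A$ is a set of descendants of a node, its root, that contains the path from the root to each of its members. We write $\A_\fb$ for the set of descendants of $\fb$ in $\A$. A \emph{fork} of $\A$ is a node with at least two children in $\A$. We call $\A$ \emph{perfect} if $\A_\fb$ contains a fork for every $\fb\in\A$. Let $W(\A)$ be the span of the vectors $v(\fb',\fb'')$ over siblings $\fb',\fb''\in\A$.

\begin{lemma}\label{tree}
There are a node $\fc$, a child $\fc'$ of $\fc$, a perfect subtree $\A'$ with root $\fc'$, and a subspace $W$ such that
\begin{enumerate}
\item every node of $\A'$ resolves every sibling of $\fc'$;
\item $W(\A'_\fb)=W$ for all $\fb\in\A'$;
\item $v(\fc',\fc'')\in W$ for some sibling $\fc''$ of $\fc'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a subtree \emph{saturated} if it contains every descendant $\fb$ of its root such that $\N(\fb)\subset\N(\fa)$ for some $\fa$ in the subtree. The whole tree is perfect and saturated, and both properties pass from $\A$ to $\A_\fb$. Choose a perfect saturated $\A$ for which $W=W(\A)$ has least dimension. It suffices to find a fork $\fc$ of $\A$ and a perfect saturated $\A'\subset\A$, rooted at a child $\fc'$ of $\fc$, that satisfies (1). Then (2) holds by minimality, and (3) holds because $\fc$ is a fork.

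\emph{Case 1: some fork $\fc$ of $\A$ has exactly one child $\fc'$ with $\N(\fc')=\N(\fc)$.} Choose a node $\fa$ that resolves all siblings of $\fc'$ but does not resolve $\fc'$. Let $\A'$ consist of the descendants of $\fc'$ that $\fa$ does not resolve. This is a saturated subtree. It is contained in $\A$, because $\A$ is saturated and contains a sibling of $\fc'$.

Suppose that some $\A'_\fb$ had no fork. Then all branches through $\fb$, except at most one, would contain a node resolved by $\fa$. So $\fa$ would resolve $\fb$, which is false. Hence $\A'$ is perfect. Finally, each $\fb\in\A'$ satisfies $\fb\not\preceq\fa$, hence $\fa\preceq\fb$, and (1) follows.

\emph{Case 2: every fork $\fc$ of $\A$ has at least two children $\fc'$ with $\N(\fc')=\N(\fc)$.} Let $\A''$ consist of the descendants of the root of $\A$ that have the same set $\N$ as the root. It is a saturated subtree of $\A$, and each of its nodes has a child in $\A''$. Starting from a node of $\A''$, follow $\A$ down to the first fork of $\A$. This path stays in $\A''$, and it ends at a fork of $\A''$. So $\A''$ is perfect. Take a fork $\fc$ of $\A''$, a child $\fc'\in\A''$, and $\A'=\A''_{\fc'}$. Each $\fb\in\A'$ lies in $\N(\fb)=\N(\fc)$, which gives (1).
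\end{proof}

\subsection{Vanishing moments}

\begin{proof}[Proof of Proposition \ref{noatom}]
Let $\Xi$ be the set of branches through the siblings of $\fc'$. If $\xi\in\Xi$ passes through the sibling $\fc''$, let $u=u(\xi)$ be the unit vector in the direction of $v(\fc',\fc'')$. For $\fb\in\A'$ and a.e. $\xi\in\Xi$, let $\xi_\fb$ be the first node of $\xi$ with $\xi_\fb\preceq\fb$, and put
$$\rho_j^\fb(\xi)=|x_j(\fb)-x_j(\xi_\fb)|.$$
Say that $\xi$ and $\xi'$ lie in the same \emph{$\fb$-class} if $\rho^\fb_j(\xi)-\rho^\fb_j(\xi')=O(r_j(\fb))$. Up to a null set, this is a countable partition of $\Xi$. It becomes finer when $\fb$ is replaced by a descendant.

We claim that for every $\fb\in\A'$, every $\fb$-class $\Gamma$, and every polynomial $g$ in the variables $u\cdot v$, $v\in W$,
\begin{equation}\label{moment}
\int_\Gamma g(u)\,\Omega(u)\,d\kappa=0.
\end{equation}
We use induction on the degree of $g$. Given $\Gamma$, fix $\xi_0\in\Gamma$ and put $\rho_j=\rho_j^\fb(\xi_0)$.

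Let $g=1$ and $\eps>0$. Choose finitely many nodes of the form $\xi_\fb$ that carry all but $\eps$ of the mass of $\Xi$. Consider the annulus with center $x_j(\fb)$ and radii $\rho_j\pm Rr_j(\fb)$. For large $R$, and then large $j$, it contains the chosen nodes that belong to $\Gamma$. It misses the other chosen nodes, and it misses $\fc'_j$. So \eqref{cluster} gives $|\int_\Gamma\Omega(u)\,d\kappa|\leq2\eps$.

Now suppose that \eqref{moment} holds for a given $g$, for all nodes of $\A'$ and all classes. Let $\fb$ be a fork of $\A'$ with children $\fb',\fb''\in\A'$, and put $v=v(\fb',\fb'')$. On a $\fb$-class $\Gamma$ define the finite limits
$$t'(\xi)=\lim_j\frac{\rho_j^{\fb'}(\xi)-\rho_j}{r_j(\fb)},\qquad t''(\xi)=\lim_j\frac{\rho_j^{\fb''}(\xi)-\rho_j}{r_j(\fb)}.$$
The function $t'$ is constant on $\fb'$-classes, and $t''$ is constant on $\fb''$-classes. Since $|x_j(\xi_{\fb'})-x_j(\xi_{\fb''})|=o(r_j(\fb))$ and $r_j(\fb)=o(r_j(\fc))$, we have $t'-t''=u\cdot v$. Summing \eqref{moment} over the finer classes gives
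$$\int_\Gamma\frac{e^{i\tau t'}-e^{i\tau t''}}{i\tau}\,g(u)\,\Omega(u)\,d\kappa=0\qquad(\tau\neq0).$$
Letting $\tau\to0$, we obtain \eqref{moment} for $(u\cdot v)g$ at $\fb$. Summing over classes, we obtain it at every ancestor of $\fb$ in $\A'$. By Lemma \ref{tree}(2), the vectors $v$ arising below any given node of $\A'$ span $W$. This completes the induction.

By Lemma \ref{tree}(3), some $u_0\in W$ has $\kappa\{u=u_0\}>0$. Take $g=((1+u\cdot u_0)/2)^q$, sum over all classes, and let $q\to\infty$. We get $\Omega(u_0)\,\kappa\{u=u_0\}=0$, a contradiction.
\end{proof}

\section{The Main Lemma and the proofs of the theorems}

\begin{mainlemma}\label{ML}
Let $m$ be an integer with $1\leq m\leq s$. If $(\mathrm F_m)$ holds, then $\T$ contains no flat measure of dimension $m$.
\end{mainlemma}

The proof occupies Sections \ref{graphsec}--\ref{finalsec}.

\begin{proof}[Proof of Theorem \ref{main}]
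Take $m\leq s$ as in Proposition \ref{flatY}. Proposition \ref{noatom} excludes $m=0$, and the Main Lemma excludes $m\geq1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{plane}]
Let $\nu\in\T$ be supported on a line. Since $\Omega$ is odd and does not vanish, $\nu$ is invariant under reflection about each point of its support. By Proposition \ref{noatom}, the support has no isolated points. So $\nu$ has arbitrarily small periods, and is flat. This proves $(\mathrm F_1)$.

Now take $\nu$ as in \eqref{growth}. We claim that, for some test kernel $\psi$, some derivative of $\psi*\nu$ does not vanish identically on $\supp\nu$. Granting this, take such a derivative of least order. The implicit function theorem then places a nonempty relatively open part of $\supp\nu$ in a $C^1$ curve. At a typical point of this part, $\nu$ has a nonzero tangent measure supported on a line \cite[Theorem 2.5]{P}. In case (ii), linear growth makes $\nu$ absolutely continuous on the curve, so the normalization $r^{-1}\nu_{z,r}$ may be used. The tangent measure belongs to $\T$ and is flat, which contradicts the Main Lemma.

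It remains to prove the claim. We may assume that $0\in\supp\nu$.

\emph{Case (i).} After an isometry of the target, $\Omega(\theta)=e^{i\gamma(\theta)}$ with $\gamma'>0$ and $\gamma(\theta+\pi)=\gamma(\theta)+\pi$. The oscillation of $\gamma(\theta)-\theta$ is less than $\pi$, so we may also assume that $|\gamma(\theta)-\theta|<\pi/2$. In polar coordinates,
$$\dv(\Omega\varphi)=\cos(\gamma(\theta)-\theta)\bigl(\varphi'(r)+\gamma'(\theta)\varphi(r)/r\bigr).$$
Take $\varphi(r)=r^{-\eps}\eta(r)$ with $0<\eps<\min\gamma'$. Here $\eta$ is smooth and nondecreasing, vanishes near $0$, and equals $1$ on $[1,\infty)$. The divergence is then nonnegative, and positive for $r\geq1$. The support of $\nu$ is not a single point, so after a dilation it contains a point with $r>1$. By \eqref{growth}, cutting $\varphi$ off at radius $R$ changes the integral of the divergence against $\nu$ by $O(R^{-\eps})$. So $\dv(\psi*\nu)(0)>0$ for some test kernel $\psi$.

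\emph{Case (ii).} Suppose that all derivatives of all the functions $\psi*\nu$ vanish at $0$. Let $\widetilde\nu$ be the sum of $\nu$ and its reflection through $0$. Let $\mathcal E$ be the space of $g\in C_c^\infty(\R^2\setminus\{0\};\R^N)$ such that $\int\partial^\beta g\,d\widetilde\nu=0$ for all $\beta$. It contains every test kernel and is invariant under $\Delta$. The identity
$$\Delta(\Omega\varphi)=\Omega\,(\varphi''+\varphi'/r)+\Omega''\varphi/r^2$$
shows by induction that $\Omega^{(2n)}\varphi\in\mathcal E$ for all $n$ and $\varphi$. By analyticity in $t$, we get $(\Omega(\theta+t)+\Omega(\theta-t))\varphi\in\mathcal E$ for all real $t$. Integrating against $\cos lt$ gives $\Omega_l\varphi\in\mathcal E$, where $\Omega_l$ is the part of $\Omega$ of frequencies $\pm l$, with $l$ odd.

Let $Q_l=r^l\Omega_l$, a harmonic polynomial, and consider the distribution
$$J(\Phi)=\int\partial^\beta\bigl[Q_l(y)\Phi(|y|^2)\bigr]\,d\widetilde\nu(y),\qquad\Phi\in C_c^\infty(\R).$$
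It is supported at $0$. If $|\beta|$ is even, it vanishes by parity. If $|\beta|$ is odd, take a cutoff $\chi$ equal to $1$ near $0$. The number $J(t^n\chi(t/\eps^2))$ does not depend on $\eps$. By linear growth it is $O(\eps^{l+2n+1-|\beta|})$ for all $\eps\in(0,\infty)$. The exponent is odd, hence nonzero, so again $J=0$.

It follows that the analytic function $(Q_le^{-|\cdot|^2})*\widetilde\nu$ vanishes to infinite order at $0$, and hence identically. By Hecke's identity, $Q_l$ annihilates the Fourier transform of $\widetilde\nu$. The $Q_l$ have no common zero other than $0$, because $\Omega$ does not vanish. So $\widetilde\nu$ has a nonzero polynomial density, contrary to linear growth.
\end{proof}

\section{Construction of the Lipschitz graph}\label{graphsec}

Suppose that $(\mathrm F_m)$ holds and that an admissible sequence $\mu_j$ converges to a flat measure of dimension $m$. After choosing coordinates and multiplying $\mu$ by a constant, the limit is $\nu^0=\H^m|_V$ with $V=\R^m\times\{0\}$. Let $\pi$ and $\pi^\perp$ be the projections onto $\R^m$ and $\R^{d-m}$.

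For $w=(a,S)$, with $a\in\R$ and $S:\R^m\to\R^{d-m}$ linear, let $\nu^w$ be the image of $(1+a)\,dp$ under $p\mapsto(p,Sp)$. A flat measure $\nu$ of dimension $m$ that is close to $\nu^0$ equals some $\nu^w$, and $|w|\approx\dist(\nu,\nu^0)$. For the nontrivial inequality, test with $(1-|y|)_+$ and $\min\{|\pi^\perp y|,(1-|y|)_+\}$.

Fix a small $\alpha\in(0,\alpha_0)$. From now on the constants in $\lesssim$ do not depend on $\alpha$, and $o(1)$ refers to $j\to\infty$ with $\alpha$ fixed. We omit the index $j$ from the objects we construct.

\subsection{The stopping time}
By Lemmas \ref{good}(4) and \ref{rigid}, all limit points of the sets $F_j$ lie in $V$. Put
$$H=H_j\cap B(0,1),\qquad F=F_j\cap B(0,R_j),\qquad\lambda=\mu_j|_F,$$
where $R_j\to\infty$ so slowly that $\sup_F|\pi^\perp|\to0$. Then $\dist(\mu_j^{x,r},\nu^0)\to0$, uniformly for $x\in H$ and $r$ in a compact subset of $(0,\infty)$. For $x\in H$ and $p\in\R^m$, define
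\begin{align*}
h(x)&=\inf\{t>0:\dist(\mu_j^{x,r},\nu^0)\leq\alpha\text{ for all }r\in[t,1]\},\\
D(p)&=\inf_{x\in H}\bigl(h(x)+|p-\pi x|\bigr).
\end{align*}
Then $\sup_Hh\to0$. If $h(x)>0$, then $\dist(\mu_j^{x,h(x)},\nu^0)=\alpha$ by continuity. The function $D$ is $1$-Lipschitz, and $|p|-1\leq D(p)\leq|p|+2$.

Above the stopping time, the measure is much flatter than the definition requires.

\begin{lemma}\label{flat}
Let $x_j\in H$, and let $t_j>0$ be bounded with $h(x_j)=O(t_j)$. Every subsequence has a further subsequence along which $\mu_j^{x_j,t_j}$ and $\lambda^{x_j,t_j}$ converge to the same measure $\nu^w$, with $w=(a,S)$ and $|w|\lesssim\alpha$. Along it, if $y_j\in F$ and $\pi(y_j-x_j)=O(t_j)$, then
\begin{equation}\label{height}
\pi^\perp(y_j-x_j)=S\pi(y_j-x_j)+o(t_j).
\end{equation}
\end{lemma}

\begin{proof}
The measures $\nu^w$ are invariant under rescaling, so we may assume that $t_j\geq h(x_j)$. Then $\limsup_j\dist(\mu_j^{x_j,Rt_j},\nu^0)\leq\alpha$ for every $R\geq1$. A subsequence therefore converges to some $\nu\in\T$ with $\dist(\nu^{0,R},\nu^0)\leq\alpha$ for all $R\geq1$. By Lemma \ref{rigid}(2) and $(\mathrm F_m)$, the measure $\nu$ is flat. By Lemma \ref{good}(2), $\lambda^{x_j,t_j}$ has the same limit.

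Suppose that $|y_j-x_j|/t_j\to\infty$ along a subsequence. The distances $|y_j-x_j|$ are bounded, so we may apply the first part at those scales. Lemma \ref{good}(4) then gives a unit vector of $V^\perp$ in some $Z(\nu^{w'})=\supp\nu^{w'}$, which is impossible. So $y_j-x_j=O(t_j)$. Lemma \ref{good}(4) at the scales $t_j$ now gives \eqref{height}.
\end{proof}

Since the points and radii in this lemma are arbitrary, its consequences hold uniformly for large $j$. For example, let $p$ and $r>0$ lie in a fixed bounded range, with $r\geq D(p)/10$. Using a point $x\in H$ with $h(x)+|p-\pi x|\leq20r$, we find that
\begin{equation}\label{cyl}
\lambda(\pi^{-1}B(p,r))\approx r^m,\qquad|\pi^\perp(y-y')|\lesssim\alpha r\ \text{ for }y,y'\in F\cap\pi^{-1}B(p,r).
\end{equation}
In particular, $F\cap\pi^{-1}\{D=0\}$ lies on a Lipschitz graph. Also, on $\{D=0\}$ the projection of $\lambda$ is comparable to Lebesgue measure. So the restriction of $\lambda$ to $\pi^{-1}\{D=0\}$ is $m$-rectifiable, and \eqref{pure} gives
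\begin{equation}\label{null}
\lambda(\pi^{-1}\{D=0\})=0\quad\text{and}\quad\H^m\{D=0\}=0.
\end{equation}

\subsection{The graph and its density}
Cover $U=\{D>0\}$ by Whitney balls $Q=B(p_Q,\ell_Q)$ of bounded overlap, with $\ell_Q=D(p_Q)/10$. Take a subordinate partition of unity $\theta_Q$ with $|\nabla^i\theta_Q|\lesssim\ell_Q^{-i}$ for $i\leq2$.

If $|p_Q|\leq2$, choose $x_Q\in H$ with $h(x_Q)+|p_Q-\pi x_Q|\leq2D(p_Q)$. By Lemma \ref{flat} there is $w_Q=(a_Q,S_Q)$, with $|w_Q|\lesssim\alpha$, such that $\lambda^{x_Q,\ell_Q}$ is $o(1)$-close to $\nu^{w_Q}$ in a fixed metric for weak convergence, uniformly in $Q$. Let $A_Q$ be the affine map with gradient $S_Q$ whose graph contains $x_Q$. If $|p_Q|>2$, then $\ell_Q\geq1/10$, and we set $a_Q=0$, $S_Q=0$, $A_Q=0$. On $U$ define
$$f=\sum_Q\theta_Qa_Q,\qquad A=\sum_Q\theta_QA_Q,\qquad\tA(p)=(p,A(p)).$$
Both $f$ and $A$ vanish outside $B(0,3)$.

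Consider the balls $Q$ that meet $B(0,10)$. At the scale $\ell_Q$, the part of $\lambda$ above any fixed dilate of $Q$ is $o(1)$-close to the image of $(1+a_Q)\,dp$ on the graph of $A_Q$. The corresponding part of $F$ lies within $o(\ell_Q)$ of that graph. Intersecting balls have comparable radii, so their data agree up to $o(1)$ at that scale. Hence, uniformly on $Q$,
\begin{equation}\label{smooth}
|f-a_Q|+\ell_Q|\nabla f|+\ell_Q^{-1}|A-A_Q|+|\nabla A-S_Q|+\ell_Q|\nabla^2A|=o(1).
\end{equation}
It follows that $|f|+|\nabla A|\lesssim\alpha$ on $U$, and that
\begin{equation}\label{near}
\dist(\tA(p),F)=o(D(p))\quad\text{uniformly for }p\in U\cap B(0,10).
\end{equation}

The map $A$ is $C\alpha$-Lipschitz. Indeed, if $|p-q|\leq\frac12\max\{D(p),D(q)\}$, this follows from the gradient bound. Otherwise it follows from \eqref{near} and \eqref{cyl} with $r=4|p-q|$. By \eqref{null} the set $U$ is dense, so $A$ extends to $\R^m$.

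Let $\sigma$ be the image of $(1+f)\,dp$ under $\tA$. Put $\tau_Q=(\theta_Q\circ\pi)(\lambda-\sigma)$ and $z_Q=\tA(p_Q)$. By \eqref{null}, $\lambda-\sigma=\sum_Q\tau_Q$. For $Q$ meeting $B(0,10)$, the description above and \eqref{smooth} give
\begin{equation}\label{tau}
\Bigl|\int g\,d\tau_Q\Bigr|\leq o(1)\,\ell_Q^m\Bigl(|g(z_Q)|+\ell_Q\sup_{\pi^{-1}Q}|\nabla g|\Bigr)\qquad(g\in C^1).
\end{equation}
Summing over $Q$, we see that $f\to0$ weakly in $L^2(\R^m)$. By \eqref{near}, $A\to0$ uniformly.

\section{The size of the stopping set}

\begin{lemma}\label{lower}
For large $j$ we have $\|f\|_{L^2}+\|\nabla A\|_{L^2}\gtrsim\alpha$.
\end{lemma}

\begin{proof}
Take any points $x=x_j\in H$ with $r=h(x)>0$, and put $p=\pi x$, so that $D(p)\leq r$. Along a subsequence, $\mu_j^{x,r}$ and $\lambda^{x,r}$ converge to $\nu^w$ with $w=(a,S)$. Since $\dist(\nu^w,\nu^0)=\alpha$, we have $|w|\gtrsim\alpha$.

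For fixed $L$, the Whitney balls meeting $B(p,Lr)$ satisfy $\ell_Q=O(r)$ and $\sum\ell_Q^m=O(r^m)$. So \eqref{tau} shows that $\sigma^{x,r}\to\nu^w$. By \eqref{near} and \eqref{height}, the maps $q\mapsto r^{-1}(A(p+rq)-\pi^\perp x)$ converge locally uniformly to $S$. Hence the mean of $(f,\nabla A)$ over $B(p,r)$ tends to $w$.

Thus, for large $j$ and all $x\in H$ with $h(x)>0$, using \eqref{cyl},
$$\alpha^2\lambda\bigl(\pi^{-1}B(\pi x,5h(x))\bigr)\lesssim\alpha^2h(x)^m\lesssim\int_{B(\pi x,h(x))}\bigl(f^2+|\nabla A|^2\bigr).$$
The points with $h(x)=0$ form a $\lambda$-null set, by \eqref{null}. Since $\lambda(H)\gtrsim1$, the lemma follows from the $5r$-covering theorem in $\R^m$.
\end{proof}

\section{The singular integral on the graph and the final contradiction}\label{finalsec}

Put $K(y)=\Omega(y)/|y|^m$. Fix a smooth nonincreasing function $\chi$ equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. For $p\in U$ let
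$$I(p)=\mathrm{p.v.}\int K(\tA(p)-y)\,\chi(|\tA(p)-y|)\,d\sigma(y).$$
This exists because $f$ and $A$ are smooth on $U$.

\begin{lemma}\label{compare}
We have $\|I\|_{L^2(B(0,4))}\to0$.
\end{lemma}

\begin{proof}
By Theorem \ref{CZ}, $I$ is bounded in $L^4(B(0,4))$. So it suffices to prove convergence in measure. For $p\in U\cap B(0,4)$ put
$$\eps=\eps(p)=D(p)/10,\qquad K_\eps(y)=K(y)\bigl(\chi(|y|)-\chi(|y|/\eps)\bigr).$$
Then $|\nabla K_\eps(y)|\lesssim(\eps+|y|)^{-m-1}$. We make three comparisons.

\emph{Small scales.} The difference $I(p)-K_\eps*\sigma(\tA(p))$ is a principal value integral over $q\in B(p,\eps)$. It vanishes by oddness if $f$ is replaced by $f(p)$ and $A$ by its affine approximation at $p$. By \eqref{smooth}, this replacement changes the integrand by at most $o(1)\,\eps^{-1}|p-q|^{1-m}$. So the difference is $o(1)$, uniformly in $p$.

\emph{The operator applied to $\mu_j$.} By \eqref{near} there is $y\in F$ with $|y-\tA(p)|=o(\eps)$. Since $m\leq s$, the function $r^{s-m}(\chi(r)-\chi(r/\eps))$ has uniformly bounded variation. So $K_\eps*\mu_j(y)=o(1)$ by Lemma \ref{good}(3). Lemma \ref{flat} gives $\mu_j(B(y,r))\lesssim r^m$ for $\eps\leq r\leq2$. The gradient bound then shows that $K_\eps*\mu_j(\tA(p))=o(1)$, uniformly in $p$.

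\emph{The difference of the measures.} Let the following sums run over the balls $Q$ that meet $B(0,5)$. On $B(\tA(p),1)$ we have
$$\mu_j-\sigma=\sum_Q\bigl(\tau_Q-\tau_Q(\R^d)\delta_{z_Q}\bigr)+\beta,\qquad\beta=\mu_j|_{B(0,6)\setminus F}+\sum_Q\tau_Q(\R^d)\delta_{z_Q}.$$
By Lemma \ref{good}(1), \eqref{tau}, and the bound $\sum_Q\ell_Q^m\lesssim1$, the total variation of $\beta$ tends to $0$. Since $|K_\eps*\beta|\lesssim T_*\beta$, Theorem \ref{CZ} shows that $K_{\eps(p)}*\beta(\tA(p))\to0$ in measure.

For $y\in\pi^{-1}Q$ we have $\eps+|\tA(p)-y|\gtrsim\ell_Q+|p-p_Q|$, because $D$ is $1$-Lipschitz. So by \eqref{tau} the remaining terms contribute at most
$$o(1)\sum_Q\frac{\ell_Q^{m+1}}{(\ell_Q+|p-p_Q|)^{m+1}}.$$
The integral of this over $p\in\R^m$ is $o(1)\sum_Q\ell_Q^m=o(1)$.
\end{proof}

\begin{proof}[Proof of Main Lemma \ref{ML}]
Write $A=bA_*$, where $b=C\alpha$ and $A_*$ is $1$-Lipschitz. For $u\in\R^m$ and $v\in\R^{d-m}$ with $|v|\leq2|u|$, expand
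$$K(u,bv)=K_0(u,v)+bK_1(u,v)+b^2K_2(u,v),$$
where $K_0(u,v)=K(u,0)$ and $K_1(u,v)=\partial_vK(u,0)v$. The $K_i$ are odd and satisfy the bounds of Theorem \ref{CZ} in this cone, uniformly in $b$. For $Y_k$ this is clear from smoothness. In the plane it follows on writing $K(u,v)=u^{-1}\Phi(v/u)$, where $\Phi\in C^2$.

After multiplying by $\chi(|u|)\chi(|v|/2|u|)$, we may apply Theorem \ref{CZ} on the graph of $A_*$. We find that the operators
$$I_ig(p)=\mathrm{p.v.}\int K_i\bigl(p-q,A_*(p)-A_*(q)\bigr)\chi(|p-q|)\,g(q)\,dq$$
are bounded on $L^2(\R^m)$, uniformly in $\alpha$ and $j$.

Since $A\to0$ uniformly, replacing $\chi(|\tA(p)-\tA(q)|)$ by $\chi(|p-q|)$ changes $I$ by $o(1)$. Thus
$$I=(I_0+bI_1+b^2I_2)(1+f)+o(1).$$
We have $I_01=0$ and $|f|\lesssim\alpha$. So Lemma \ref{compare} yields
$$\|I_0f+bI_11\|_{L^2(B(0,4))}\lesssim\alpha^2+o(1).$$

Now apply $L_V$. By Lemma \ref{riesz}, the $V$-component and the $V^\perp$-component of $L_V(I_0f+bI_11)$ are
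$$\mathrm{p.v.}\!\int\frac{p-q}{|p-q|^{m+1}}\,\chi(|p-q|)f(q)\,dq\quad\text{and}\quad\mathrm{p.v.}\!\int\frac{A(p)-A(q)}{|p-q|^{m+1}}\,\chi(|p-q|)\,dq.$$
Both vanish outside $B(0,4)$, and both are given by Fourier multipliers. The first multiplier is asymptotic to a nonzero multiple of $\xi/|\xi|$ at infinity. The second is
$$\int\bigl(1-\cos(\xi\cdot u)\bigr)\chi(|u|)\,|u|^{-m-1}\,du,$$
which is $\gtrsim|\xi|$ for large $|\xi|$.

The functions $f$ and $A$ are bounded, are supported in $B(0,3)$, and tend weakly to $0$. So their Fourier transforms tend to $0$ uniformly on bounded sets. Plancherel's theorem now gives
$$\|f\|_{L^2}+\|\nabla A\|_{L^2}\lesssim\alpha^2+o(1).$$
For small $\alpha$ and large $j$, this contradicts Lemma \ref{lower}.
\end{proof}

\end{document}
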